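\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\font\russ=wncyr10
\def\sha{\hbox{\russ\char88}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\rgamma}{\mathsf{R}\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\per}{per}
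\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title{Derivatives of Kato's Euler system modulo squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Generalized Perrin-Riou Conjecture of Burns, Kurihara and Sano predicts the leading terms of Kato's zeta elements for an elliptic curve $E/\QQ$ at an odd prime $p$. Main conjectures determine these terms only up to a $p$-adic unit. We determine them up to a square, in every rank and for every type of reduction. The $p$-adic analytic order of the Tate--Shafarevich group is shown to agree, modulo squares, with a rational number independent of $p$, namely the analytic order for a quadratic twist of rank zero. By the Birch and Swinnerton-Dyer Formula in rank zero it is therefore a square. For $p=3$ this gives exact cases of the Refined Mazur--Tate Conjecture in every rank greater than one.
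\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $E/\QQ$ be an elliptic curve of conductor $N$ and rank $r$, let $p$ be an odd prime, and let $S$ be a finite set of primes containing the divisors of $Np$. For an abelian $p$-extension $F/\QQ$ unramified outside $S$, Kato \cite{Kato} constructed a zeta element $z_F$. We normalize it by the real N\'eron period $\Omega^+$. Burns, Kurihara and Sano \cite{BKS} study its Darmon norm
\[ \cN_{F/\QQ}(z_F)=\sum_{\sigma\in\Gal(F/\QQ)}\sigma(z_F)\otimes\sigma^{-1} \]
in the following setting.

\begin{hypothesis}\label{hyp}
One has $E(\QQ)[p]=0$ and $r>0$, and $\sha(E/\QQ)[p^\infty]$ is finite.
\end{hypothesis}

Let $I_F$ be the augmentation ideal of $\ZZ_p[\Gal(F/\QQ)]$. For $t\in\QQ_p$, let $\eta(t)$ be the algebraic Birch and Swinnerton-Dyer element of \cite[Def.~2.17]{BKS}, formed with $t$ in place of $\#\sha(E/\QQ)$; see \eqref{eta t}. The algebraic form of their Generalized Perrin-Riou Conjecture, which they call the Refined Mazur--Tate Conjecture \cite[Conj.~2.19]{BKS}, says that $\cN_{F/\QQ}(z_F)$ vanishes modulo $I_F^{r-1}$ and that
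\begin{equation}\label{finite}
\cN_{F/\QQ}(z_F)\equiv{\rm Boc}_F(\eta(t)) \pmod{I_F^r}
\end{equation}
for $t=\#\sha(E/\QQ)$. Here ${\rm Boc}_F$ is the Bockstein regulator map. Over the cyclotomic $\ZZ_p$-extension $\QQ_\infty$, the prediction \cite[Conj.~4.16]{BKS} is that the Iwasawa--Darmon derivative satisfies
\begin{equation}\label{infinite}
\kappa_\infty=t\cdot\frac{\Eul_S(E)\Tam(E)}{\#E(\QQ)_{\rm tors}^2}\cdot R_\omega^{\rm Boc}
\end{equation}
for the same $t$.

In \cite[Th.~1.3]{BKS} the order of vanishing is proved under hypotheses on the Galois image and on local torsion. In \cite[Th.~7.3]{BKS} the formula \eqref{infinite} is deduced, up to $\ZZ_p^\times$, from the Iwasawa Main Conjecture. Since then Bullach and Burns \cite{BB}, and Sakamoto and Kurihara \cite{SK}, have proved one inclusion of the equivariant main conjecture when the Galois image is large. This removes the local hypotheses, and Bullach and Honnor \cite{BH} have applied it to the conjectures of Mazur and Tate. The Main Conjecture itself is known in many cases \cite{SU,FW,CLW,Xu}.

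These results concern ideals, and so leave $t$ undetermined by a unit. In rank one Heegner points give further information (see \cite{BDV,BKS2}). For $r>1$ we know of no earlier general result about this unit. Our aim is to determine its class modulo squares.

\subsection{The main results}

In Definition \ref{def sha} we extract from Kato's Euler system a number $\sha_p(E)\in\QQ_p$, the \emph{$p$-adic analytic order} of the Tate--Shafarevich group. The formula \eqref{infinite} holds for $t=\sha_p(E)$, but the definition makes sense even if $R^{\rm Boc}_\omega=0$. For a curve $E'$ with $L(E',1)\neq0$ we put
\[ \sha_{\rm an}(E'):=\frac{L(E',1)\cdot\#E'(\QQ)_{\rm tors}^2}{\Omega^+(E')\Tam(E')}\in\QQ^\times. \]

\begin{theorem}\label{main1}
Let $K$ be a quadratic field in which all prime divisors of $2N$ split, and suppose that the twist $E^K$ satisfies $L(E^K,1)\ne0$. Then $\sha_p(E)/\sha_{\rm an}(E^K)$ is a square in $\QQ_p$ for every odd prime $p$ that satisfies Hypothesis \ref{hyp}.
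\end{theorem}

Such fields always exist, and one can require any finite set of primes to split in them \cite[Th.~B]{FH}. The theorem allows additive reduction at $p$, reducible $E[p]$ and complex multiplication. It assumes neither a main conjecture nor the non-degeneracy of a height pairing.

The recent preprint \cite{OAI} proves the full Birch and Swinnerton-Dyer Formula for elliptic curves over $\QQ$ of Selmer corank at most one. In particular $\sha_{\rm an}(E^K)=\#\sha(E^K/\QQ)$, and this is a square by Cassels' theorem. The remaining statements of this section use \cite{OAI}, and they use it only to know that $\sha_{\rm an}(E^K)$ is a square. For a given curve, one computation with modular symbols can replace it for all $p$ at once.

\begin{theorem}\label{main2}
Assume Hypothesis \ref{hyp}. Then $\sha_p(E)=s^2$ for some $s\in\QQ_p$, and the following hold.
\begin{itemize}
\item[(i)] The formula \eqref{infinite} holds with $t=s^2$.
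\item[(ii)] Suppose that the image of $G_\QQ$ in ${\rm Aut}(T_p(E))$ contains ${\rm SL}_2(\ZZ_p)$. If $p=3$, suppose also that $F$ is unramified at the primes $\ell\ne3$ dividing $N$. Then $s\in\ZZ_p$, the element $\cN_{F/\QQ}(z_F)$ vanishes modulo $I_F^{r-1}$, and \eqref{finite} holds with $t=s^2$.
\item[(iii)] If $E[p]$ is irreducible and the Iwasawa Main Conjecture holds, then $s^2/\#\sha(E/\QQ)[p^\infty]$ is the square of a unit of $\ZZ_p$.
\end{itemize}
\end{theorem}

That (i) and (ii) hold with \emph{some} constant follows formally from \cite{Kato,BB,SK} by the descent argument of \cite[\S7]{BKS}. The new assertion is that the constant is a square. Since the square of a $3$-adic unit is $1$ modulo $3$, this has an exact consequence.

\begin{corollary}\label{cor3}
Let $p=3$. Suppose that $E$ is semistable, has good reduction at $3$ and has surjective $3$-adic representation, that $r\ge2$, and that $\sha(E/\QQ)$ is finite. Then the Refined Mazur--Tate Conjecture holds for every abelian field $F$ of conductor prime to $N$ whose Galois group has exponent $3$.
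\end{corollary}

There is also a consequence for the conjecture of Mazur, Tate and Teitelbaum. We use the notation of \cite[\S6]{BKS}.

\begin{corollary}\label{corbsd}
Assume Hypothesis \ref{hyp} and that the reduction at $p$ is not additive. Then the $p$-adic Birch and Swinnerton-Dyer Formula holds with $s^2$ in place of $\#\sha(E/\QQ)$. For instance, if $p\nmid N$, then
\[ \Bigl(1-\frac1\alpha\Bigr)^{-1}\Bigl(1-\frac1\beta\Bigr)\cL^{(r)}_{S,p}=s^2\cdot\frac{\Eul_S(E)\Tam(E)}{\#E(\QQ)_{\rm tors}^2}\cdot R_p. \]
\end{corollary}

\begin{remark}
We fall short of the expected equality $s^2=\#\sha(E/\QQ)$. The method does not distinguish $E(\QQ)$ from other lattices in the Selmer group, and a change of lattice multiplies the regulator by a square. Nor do we prove that $s\ne0$ in cases where the Main Conjecture is not available.
\end{remark}

\subsection{The method}

We approximate $E$ $p$-adically by newforms $g_n$ of higher level whose Selmer groups are finite. Once local monodromy factors are removed, the central values of the $g_n$ converge to a Pl\"ucker coordinate of a Lagrangian subspace of a split quadratic space. The leading term of the zeta element of $E$ is another coordinate of the same subspace, and the ratio of the two is the square of a Pfaffian. The formulas of Waldspurger and Gross then compare the central values of $g_n$ and its quadratic twist modulo squares.

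Several ingredients are borrowed. Lowering Selmer ranks by raising the level is the method of Bertolini--Darmon \cite{BD} and W.~Zhang \cite{WZ}, and we take limits along an ultrafilter as Sweeting does \cite{Sw}. The $g_n$ are constructed by Ramakrishna's method \cite{Ram}, in the relative form due to Fakhruddin, Khare and Patrikis \cite{FKP}. Congruences between zeta elements are proved under residual hypotheses by Nakamura \cite{Nak}; we obtain those that we need from Mazur's principle \cite{Ri2}. Alternating matrices and Lagrangians are used to describe Selmer groups in \cite{MR,PoR}. Central values modulo squares are studied over function fields by Abdurrahman and Venkatesh \cite{AV}.

\subsection{General notation}

We fix an isomorphism $\CC\simeq\CC_p$ and write $c$ for complex conjugation. For $a,b\in\QQ_p$ we write $a\sim b$ if $a=bx^2$ with $x\in\QQ_p^\times$. Zero counts as a square, so the squares form a closed subset of $\QQ_p$.

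We put $T=T_p(E)$ and $V=T[1/p]$, and write $\rho$ for the Galois action and $\omega$ for a N\'eron differential. We set $\Eul_S(E)=\prod_{\ell\in S}\#E^{\rm ns}(\mathbb F_\ell)/\ell$.

Let $\Gamma=\Gal(\QQ_\infty/\QQ)$ and $\Lambda=\ZZ_p[[\Gamma]]$, and let $\sigma_\ell\in\Gamma$ be the arithmetic Frobenius at $\ell\ne p$. The group $G_\QQ$ acts on group rings through the inverse of the tautological character. Specialization at the trivial character is written $x\mapsto x(0)$.

\section{The $p$-adic analytic order of the Tate--Shafarevich group}

\subsection{Duality}\label{signs}

The Weil pairing induces symmetric local pairings $\langle-,-\rangle_v$ on $H^1(\QQ_v,T)$ and $H^1(\QQ_v,T/p^m)$. As $-1$ need not be a square, two signs have to be fixed. We make the choices used in \cite[\S6.4]{BKS}.

First, let $0\to\ZZ_p(1)\xrightarrow{i}T\xrightarrow{j}\ZZ_p\to0$ be the Tate module of a Tate curve over $\QQ_\ell$, where $j$ sends a compatible system of roots of the Tate period to $1$. We require that
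\begin{equation}\label{sign1}
\langle i\kappa(a),y\rangle_\ell=(jy)({\rm rec}(a))\qquad(a\in\QQ_\ell^\times).
\end{equation}
Here $\kappa$ is the Kummer map and ${\rm rec}(\ell)$ is an arithmetic Frobenius.

The plane $H^1(\QQ_p,V)$ has two isotropic lines, one of which is $H^1_f(\QQ_p,V)$. Let $f_0$ be the linear form that is $\log_\omega$ on this line and zero on the other. Then $t_0:=\exp^*_\omega$ is characterized by
\begin{equation}\label{at p}
\langle x,y\rangle_p=f_0(x)t_0(y)+t_0(x)f_0(y).
\end{equation}

Second, let $H^1_{\rm str}$ be the kernel of $H^1(\ZZ_S,V)\to H^1(\QQ_p,V)$. Global duality gives a perfect pairing $(-,-)$ between $H^2(\ZZ_S,V)$ and $H^1_{\rm str}$. For $\ell\notin S$, let $\partial:H^1_{/f}(\QQ_\ell,T/p^m)\to H^2(\ZZ_S,T/p^m)$ be the connecting map of the localization sequence. We require that
\begin{equation}\label{sign2}
(\partial x,y)=\langle x,y\rangle_\ell
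\end{equation}
for all $y$ in the lattice of $H^1_{\rm str}$ given by compactly supported cohomology.

\subsection{Kato's Euler system}\label{sec kato}

Put $H(M)=H_1(X_0(M)(\CC),\ZZ_p)=T_p(J_0(M))$. Let $g$ be a newform of weight two on $\Gamma_0(M)$ with coefficients in $\ZZ_p$. Let $T_g$ be a stable lattice in its Galois representation, with a perfect equivariant alternating pairing into $\ZZ_p(1)$, and let $\pi:H(M)\to T_g$ be a non-zero equivariant map. Through $\pi$, the differential $2\pi i\,g(\tau)d\tau$ defines a period map $\per:T_g\to\CC_p$ and a logarithm $\log_g:H^1_f(\QQ_p,T_g)\to\QQ_p$.

Let $\chi$ be trivial, or the character of a quadratic field $K$ in which $p$ splits. We identify $T_g^\chi=T_g\otimes\chi$ with $T_g$ over $K$, and hence over $\QQ_p$. Choose $\gamma\in T_g\setminus\{0\}$ with $c\gamma=\chi(-1)\gamma$. By \cite[Th.~12.5(1)]{Kato} there is a class $z$ in the Iwasawa cohomology of $T_g^\chi[1/p]$ whose dual exponentials give the $S$-truncated twisted $L$-values divided by $\per(\gamma)$. In particular,
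\begin{equation}\label{recip}
\langle z(0),y\rangle_p=\frac{L_S(g,\chi,1)}{\per(\gamma)}\log_g(y)\qquad(y\in H^1_f(\QQ_p,T_g)).
\end{equation}
Adding a prime $\ell$ to $S$ multiplies $z$ by the Euler polynomial of $g\otimes\chi$ evaluated at $\ell^{-1}\sigma_\ell^{-1}$. If $T_g=T$ and $\gamma$ is the class of the real locus of the twist $E^\chi$, then $z$ is the zeta element of $E^\chi$.

Suppose that $T_g^\chi$ is unramified outside $S$ and that $H^0(\QQ,T^\chi_g/p)=0$. Then $\rgamma(\ZZ_S,T^\chi_g\otimes\Lambda)[1]$ is represented by a complex
\[ \Lambda^{h+1}\xrightarrow{\ d\ }\Lambda^h \]
in degrees $0$ and $1$. We call $d$ a \emph{presentation}. The same notion applies to other coefficient rings. If $d_1,\dots,d_h$ are the rows of $d$, we define $\Delta(d)\in\ker d$ by
\[ \phi(\Delta(d))=\det(\phi,d_1,\dots,d_h)\quad\text{for all linear forms $\phi$.} \]
Let $\varpi$ generate the kernel of $\chi_{\rm cyc}^{-1}:\Lambda\to\ZZ_p$. Then $\varpi\notin p\Lambda$ and $\varpi(0)\ne0$.

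\begin{theorem}[{Kato \cite[Th.~12.4 and 12.5(3)]{Kato}}]\label{kato}
One has $\Delta(d)\neq0$, and $z=\cL\cdot\Delta(d)$ with $\varpi\cL\in\Lambda[1/p]$.
\end{theorem}

This is a restatement of Kato's divisibility, since a greatest common divisor of the coordinates of $\Delta(d)$ generates the characteristic ideal of ${\rm coker}\,d$. The factor $\varpi$ allows for the local term in \cite[Th.~12.5(3)]{Kato}.

\subsection{The leading term}\label{leading}

Here we assume only that $E(\QQ)[p]=0$. Let $y=(y_1,\dots,y_a)$ be a basis of $H^1_{\rm str}$. Then $H^1(\ZZ_S,V)$ has dimension $a+1$. Take a presentation $d$ for $T\otimes\Lambda$. After multiplying $d$ by a matrix in ${\rm GL}_h(\QQ_p)$, we may assume that the first $a$ coordinates of $\QQ_p^h$ induce the forms $(-,y_i)$ on $H^2(\ZZ_S,V)$. Then $d_i(0)=0$ for $i\le a$, and the other rows of $d(0)$ are independent.

Write $z=\cL\Delta(d)$, and define $\eta_y\in\bigwedge^{a+1}H^1(\ZZ_S,V)$ by
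\begin{equation}\label{def eta}
(\phi_0\wedge\dots\wedge\phi_a)(\eta_y)=\cL(0)\det(\phi_0,\dots,\phi_a,d_{a+1}(0),\dots,d_h(0)).
\end{equation}
Two presentations differ by changes of basis and trivial summands, so $\eta_y$ does not depend on $d$. A change of $y$ divides $\eta_y$ by its determinant. Adding $\ell$ to $S$ multiplies $\eta_y$ by $\#E^{\rm ns}(\mathbb F_\ell)/\ell$, because the complex does not change after localization at the augmentation ideal.

Choose $y_0\in H^1(\ZZ_S,V)\setminus H^1_{\rm str}$. By global reciprocity its localization at $p$ is isotropic, so exactly one of $f_0(y_0)$ and $t_0(y_0)$ is non-zero. Scale $y_0$ so that this value is $1$, and write
\begin{equation}\label{def zeta}
\eta_y=\zeta(E)\cdot y_0\wedge\dots\wedge y_a,\qquad \mathfrak s(E):=\frac{\zeta(E)}{\Eul_S(E)\Tam(E)}.
\end{equation}
Up to $\sim$, the number $\mathfrak s(E)$ depends only on $E$ and $p$. If $L(E,1)\ne0$, then $a=0$, and \eqref{recip} gives $\mathfrak s(E)\sim\sha_{\rm an}(E)$.

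Now assume Hypothesis \ref{hyp}. Then $H^1(\ZZ_S,V)=\QQ_p\otimes E(\QQ)$ and $a=r-1$. This time scale $y_0$ so that $y_0\wedge\dots\wedge y_a$ generates $\bigwedge^r_\ZZ E(\QQ)_{\rm tf}$. The element $\eta(t)$ attached to the basis of $\bigwedge^{r-1}H^2(\ZZ_S,V)$ dual to $y$ is
\begin{equation}\label{eta t}
\eta(t)=t\cdot\frac{\Eul_S(E)\Tam(E)}{\#E(\QQ)_{\rm tors}^2}\log_\omega(y_0)\cdot y_0\wedge\dots\wedge y_a
\end{equation}
(compare \cite[Rem.~4.14]{BKS}).

\begin{definition}\label{def sha}
The number $\sha_p(E)\in\QQ_p$ is defined by $\eta_y=\eta(\sha_p(E))$.
\end{definition}

It is independent of $y$ and $S$, and $\sha_p(E)\sim\mathfrak s(E)$.

\begin{proposition}\label{descent}
Parts (i) and (ii) of Theorem \ref{main2} hold with $\sha_p(E)$ in place of $s^2$. Under the assumptions of (iii), $\sha_p(E)/\#\sha(E/\QQ)[p^\infty]$ is a unit.
\end{proposition}

\begin{proof}
This is the argument of \cite[\S7.4]{BKS}. In case (ii), put $R=\ZZ_p[[\Gal(F\QQ_\infty/\QQ)]]$, let $J$ be its augmentation ideal and let $d$ be a presentation for $T\otimes R$. The zeta element over $F\QQ_\infty$ lies in the image of the determinant of cohomology; that is, it equals $\cL_F\Delta(d)$ for some $\cL_F\in R$. For $p>3$ this is proved in \cite[\S9]{BB} at each finite layer, and it passes to the limit by compactness. For $F$ unramified at the bad primes other than $p$ it follows from \cite[Th.~1.1 and 1.3]{SK}. Corestriction to $\QQ_\infty$ sends $\cL_F$ to the element $\cL$ of Theorem \ref{kato}.

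Choose bases so that the first $r-1$ rows and the first $r$ columns of $d$ have entries in $J$. These rows correspond to a basis $y$ of the dual of $H^2(\ZZ_S,T)_{\rm tf}$. Let $\delta$ be the determinant of the complementary square block. Modulo $J^2$, the upper left block is the Bockstein map of \cite[\S2.3]{BKS}; the sign in its definition is supplied by the shift $[1]$. The maximal minors that contain the first $r$ columns lie in $J^r$. The others are congruent modulo $J^r$ to $\delta(0)$ times the maximal minors of the Bockstein map. Hence $\cN_{F/\QQ}(z_F)$ vanishes modulo $I_F^{r-1}$ and has leading term ${\rm Boc}_F(\eta_y)$. The same computation with $R=\Lambda$ proves (i), for which Theorem \ref{kato} suffices.

Finally, $\delta(0)$ generates $\#H^2(\ZZ_S,T)_{\rm tors}\ZZ_p$. If $E[p]$ is irreducible, the lattice formula of \cite[\S2.5]{BKS} therefore gives
\[ \sha_p(E)\ZZ_p=\cL(0)\,\#\sha(E/\QQ)[p^\infty]\,\ZZ_p. \]
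In case (ii) one has $\cL\in\Lambda$, and the Main Conjecture says that $\cL\in\Lambda^\times$.
\end{proof}

\subsection{Reduction to a product formula}

The results of the introduction follow from the next theorem, which needs no assumption on ranks or on Tate--Shafarevich groups.

\begin{theorem}\label{key}
Suppose that $E(\QQ)[p]=0$, and let $K$ be a quadratic field in which all prime divisors of $2Np$ split. Then $\mathfrak s(E)\mathfrak s(E^K)$ is a square in $\QQ_p$.
\end{theorem}

Let $D$ be the discriminant of $K$ and $\chi_K$ its character. We take $\sqrt D$ in $\RR_{>0}$ or $i\RR_{>0}$. Over $K$ we identify $E^K$ with $E$, so that its N\'eron differential is $\omega/\sqrt D$. Inertia at a prime dividing $D$ acts on $E^K[p]$ as $-1$, and so $E^K(\QQ)[p]=0$.

\begin{lemma}\label{tam}
Suppose that all prime divisors of $2N$ split in $K$, and let $\Delta_E$ be the minimal discriminant of $E$. Then $\Tam(E)\Tam(E^K)$ is twice a square if $D$ and $\Delta_E$ are both negative, and is a square otherwise.
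\end{lemma}

\begin{proof}
The two curves have the same Tamagawa factors at the divisors of $N$. At $\ell\mid D$ the twist has type ${\rm I}_0^*$, with Tamagawa factor $\#E(\QQ_\ell)[2]\in\{1,2,4\}$. This is $2$ exactly when $(\frac{\Delta_E}{\ell})=-1$. The product of these symbols is $\chi_K(\Delta_E)=\chi_K({\rm sgn}\,\Delta_E)$.
\end{proof}

We shall twice use the following theorem of Vign\'eras and Waldspurger \cite{Wa}.

\begin{theorem}\label{wald}
Let $g$ be a newform of weight two on $\Gamma_0(M)$. Let $\chi_1,\chi_2$ be characters of order at most two, with discriminants $D_1,D_2$ of the same sign, such that $\chi_i(\ell)=1$ for all $\ell\mid 2M$. If $L(g,\chi_1,1)\ne0$, then $\sqrt{D_2/D_1}\,L(g,\chi_2,1)/L(g,\chi_1,1)$ is a square in the coefficient field of $g$.
\end{theorem}

\begin{proof}[Proofs of the results of the introduction]
By Theorem \ref{wald} and Lemma \ref{tam}, the class of $\sha_{\rm an}(E^K)$ in $\QQ^\times/\QQ^{\times2}$ is the same for all $K$ allowed in Theorem \ref{main1}. So we may assume that $p$ splits in $K$. Theorem \ref{main1} is then a case of Theorem \ref{key}. Together with \cite{OAI} and Proposition \ref{descent}, it gives Theorem \ref{main2}.

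In Corollary \ref{cor3}, Ribet's theorem shows that $E[3]$ is ramified at some prime dividing $N$. The Main Conjecture thus holds by \cite{SU} in the ordinary case, and it holds by \cite{CLW} in the supersingular case. Hence $s^2/\#\sha(E/\QQ)$ is the square of a unit and lies in $1+3\ZZ_3$. The element $\eta(\#\sha(E/\QQ))$ is integral \cite[\S2.5]{BKS}, and $3$ kills $I_F^{r-1}/I_F^r$. The corollary follows.

Corollary \ref{corbsd} follows by pairing \eqref{infinite} with a point of infinite order and applying \cite[Th.~5.6, 5.11 and 6.2]{BKS}, as in the proof of \cite[Cor.~6.6]{BKS}.
\end{proof}

It remains to prove Theorem \ref{key}. From now on $K$ is as in that theorem, $S$ contains the divisors of $D$, and $\chi$ runs over $\{1,\chi_K\}$.

\section{Level raising}

\subsection{Auxiliary primes}

Fix a non-principal ultrafilter on the natural numbers. The phrase `almost all $n$' and all limits in $n$ refer to it. A sequence in a compact Hausdorff space has a limit, and so does a sequence of finite groups of bounded order. The letter $C$ denotes a constant independent of $n$, which may increase in the course of an argument.

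An \emph{auxiliary prime} is a sequence $\ell=(\ell_n)$ of primes tending to infinity, with chosen Frobenius elements, such that $\rho(\Fr_{\ell_n})\to\rho(c)$. Then $\ell_n\to-1$ in $\ZZ_p$ and $\sigma_{\ell_n}\to1$ in $\Gamma$. We call $\ell$ split or inert if almost all $\ell_n$ are so in $K$.

Let $\Sigma$ be a finite set of auxiliary primes, with distinct $n$-th terms for almost all $n$, and let $S_n$ be the union of $S$ with these terms. Put $L=K(E[p^\infty])$. For a $p$-adic representation $B$ of $\Gal(L/\QQ)$ with a stable lattice $B^\circ$, set
\[ \bH^1_\Sigma(B)=\QQ_p\otimes\varprojlim_m\,\lim_n H^1(\ZZ_{S_n},B^\circ/p^m), \]
and define $\bH^1(\ell,B)$ in the same way from local cohomology. These spaces have finite dimension, and $\bH^1_\emptyset(B)=H^1(\ZZ_S,B)$. The limits preserve exact sequences of finite groups. Hence global reciprocity, Poitou--Tate duality and the Greenberg--Wiles formula remain valid.

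Since $K$ is ramified at a prime not dividing $Np$, there are two elements $\sigma\in\Gal(L/\QQ)$ with $\rho(\sigma)=\rho(c)$, one trivial on $K$ and the other not. Let $\ad$ be the space of endomorphisms of $V$ of trace zero.

\begin{lemma}\label{cheb}
Fix such a $\sigma$. Let $B_1,\dots,B_k$ be irreducible constituents of $V^\chi$, $\ad$ or $\ad(1)$ on which $G_\QQ$ has infinite image. Let $x_i\in\bH^1_\Sigma(B_i)$ be non-zero, and let $\lambda_i$ be a non-zero $\sigma$-invariant linear form on $B_i$. Then there is an auxiliary prime $\ell\notin\Sigma$ whose Frobenius tends to $\sigma$, such that $\lambda_i(x_i(\Fr_\ell))\ne0$ for all $i$.
\end{lemma}

\begin{proof}
The Lie algebra of $\Gal(L/\QQ)$ is reductive, and it acts semisimply on $B_i$ with no invariants. By Lazard's theorem $H^*(\Gal(L/\QQ),B_i)=0$. So the groups $H^1(\Gal(L/\QQ),B_i^\circ/p^m)$ have bounded exponent.

After scaling, represent the $x_i$ by cocycles $x_{i,n}$ modulo powers of $p$ that tend to infinity. The images of $G_L$ under $(x_{i,n})_i$ converge to a Galois stable $\ZZ_p$-submodule $X$ of $\bigoplus B_i^\circ$. By the first paragraph its projection to $B_i$ is non-zero, and so spans $B_i$.

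Lift $\sigma$ to $G_\QQ$. For $h_n\in G_L$, the number $\lim_n\lambda_i(x_{i,n}(h_n\sigma))$ is a non-constant affine function of the point of $X$ defined by $(h_n)$. Choose a point at which none of these $k$ functions vanishes. By Chebotarev's theorem there is a prime $\ell_n>n$ outside $S_n$ whose Frobenius agrees with $h_n\sigma$ on $K(E[p^n])$ and on the field cut out by the $x_{i,n}$.
\end{proof}

\subsection{Vanishing of Selmer groups}

Locally at $\ell_n$ one has $T^\chi/p^m\simeq\mu_{p^m}\oplus\ZZ/p^m$ for almost all $n$. So $\bH^1(\ell,V^\chi)$ is a hyperbolic plane. Its isotropic lines are the \emph{ramified line}, coming from the first summand, and the \emph{unramified line}, coming from the second.

We now give each $\ell\in\Sigma$ a sign $\epsilon_\ell=\pm1$, and put
\[ \Sigma^\pm_\chi=\{\ell\in\Sigma:\epsilon_\ell\chi(\ell)=\pm1\}. \]
Let $\Sel_\Sigma(V^\chi)\subset\bH^1_\Sigma(V^\chi)$ consist of the classes that lie in $H^1_f$ at $p$, in the ramified line at $\Sigma^+_\chi$, and in the unramified line at $\Sigma^-_\chi$. Split primes of sign $-1$ can be added to $\Sigma$ without changing these spaces.

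\begin{lemma}\label{kill}
One can choose $\Sigma$ so that $\Sel_\Sigma(V^\chi)=0$ for both $\chi$, and so that $\Sigma$ contains no inert prime if $D>0$ and exactly one if $D<0$.
\end{lemma}

\begin{proof}
Suppose that we add a prime $\ell$ with $\epsilon_\ell\chi(\ell)=1$. By duality, the image in $\bH^1(\ell,V^\chi)$ of the Selmer group relaxed at $\ell$ is its own annihilator, so it is one of the two isotropic lines. Hence $\dim\Sel_\Sigma(V^\chi)$ drops by one if localization at $\ell$ is non-zero on $\Sel_\Sigma(V^\chi)$, and rises by one otherwise.

Start from $\Sigma=\emptyset$. The root numbers of $E$ and $E^K$ differ by the sign of $D$. By the $p$-parity theorem \cite{DD}, the two dimensions have the same parity exactly when $D>0$. If $D<0$, add one inert prime. This changes just one of the dimensions, so the parities now agree.

If the dimensions are not both zero, Lemma \ref{cheb} gives a split prime of sign $+1$ that lowers each non-zero dimension. Since the parities agree, the larger dimension decreases. We repeat this until both vanish.
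\end{proof}

\subsection{Construction of newforms}

Fix a generator $\zeta$ of $\ZZ_p(1)$. For a prime $\ell\neq p$, let $\tau$ be an element of inertia that acts on the $p$-power roots of $\ell$ through $\zeta$. We consider the tame representations of $G_{\QQ_\ell}$ given in a basis $e_1,e_2$ by
\begin{equation}\label{steinberg}
\Fr\mapsto\epsilon\begin{pmatrix}\ell&0\\0&1\end{pmatrix},\qquad
\tau\mapsto\begin{pmatrix}1&c_\ell\\0&1\end{pmatrix},\qquad c_\ell\in\ZZ_p.
\end{equation}

\begin{proposition}\label{lift}
After split primes of sign $-1$ are added to $\Sigma$, there are, for almost all $n$, newforms $g_n$ of weight two on $\Gamma_0(M_n)$, where $M_n=N\prod_{\ell\in\Sigma}\ell_n$, with the following properties.
\begin{itemize}
\item[(a)] The Galois representation of $g_n$ has a model $\rho_n:G_\QQ\to{\rm GL}(T)$ with $\rho_n\equiv\rho\pmod{p^{m_n}}$, where $m_n\to\infty$.
\item[(b)] At $\ell_n$ it has the form \eqref{steinberg}, with $\epsilon=\epsilon_\ell$ and $c_{\ell_n}\ne0$.
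\item[(c)] The Euler factors of $g_n$ at the primes in $S$ converge to those of $E$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Local conditions.} Let $\ad^\circ$ be the lattice in $\ad$ defined by $T$. For $v\in S$, let $\cC_v$ be the set of homomorphisms $G_{\QQ_v}\to{\rm GL}(T)$ of determinant $\chi_{\rm cyc}$ in a small neighbourhood of $\rho$. For $v=p$ we also require them to be potentially semistable, with the Hodge--Tate weights and inertial type of $\rho$.

The Weil--Deligne representation of $E$ at $v$ is pure. So $\cC_v$ is a $p$-adic manifold, of dimension $3$ for $v\ne p$ and $4$ for $v=p$ (see \cite{Kis}, \cite[\S1]{All} and \cite[\S4]{FKP}). The Weil--Deligne representation varies continuously on it. After shrinking $\cC_v$, the conductor is therefore constant and the Euler factor is continuous. The tangent space at $\rho$ defines a saturated submodule $Z_v\subset Z^1(G_{\QQ_v},\ad^\circ)$, whose image in cohomology spans $H^1_f(\QQ_v,\ad)$. The implicit function theorem gives the following property for each fixed $j$.
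\begin{itemize}
\item[$(*)$] If $\varrho\in\cC_v$ is close enough to $\rho$, $m$ is large enough and $x\in Z_v/p^j$, then $(1+p^mx)\varrho$ is congruent modulo $p^{m+j}$ to an element of $\cC_v$.
\end{itemize}

For $v=\ell_n$, take for $e_1$ and $e_2$ eigenvectors of $\rho(c)$ with eigenvalues $-\epsilon_\ell$ and $\epsilon_\ell$. Let $\mathfrak n$ and $\mathfrak h$ be the upper nilpotent and diagonal lines of $\ad^\circ$. Let $\cC_v$ consist of the conjugates of the representations \eqref{steinberg}. Since $\ell_n\not\equiv1\pmod p$, the group $H^1(\QQ_v,\mathfrak n/p^j)$ is free of rank one over $\ZZ/p^j$, and it corresponds to varying $c_{\ell_n}$. So $(*)$ holds, uniformly in $n$, for the cocycles whose classes lie in this group.

\emph{The adjoint Selmer group.} These conditions define $X\subset\bH^1_\Sigma(\ad)$, and the dual conditions define $X^*\subset\bH^1_\Sigma(\ad(1))$. The local terms in the Greenberg--Wiles formula are $+1$ at $p$, $-1$ at infinity and $0$ elsewhere. Thus $\dim X=\dim X^*$.

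Suppose that $x\in X$ and $x^*\in X^*$ are non-zero. We claim that there is a split auxiliary prime $\ell$, of sign $-1$, such that $x(\Fr_\ell)$ has non-zero $\mathfrak h$-component and $x^*(\Fr_\ell)$ pairs non-trivially with $\mathfrak n$. Without complex multiplication, $\ad$ is irreducible and this is Lemma \ref{cheb}.

With complex multiplication, $\ad=B_1\oplus B_2$. Here $B_1$ is the line spanned by an endomorphism of $E$ of trace zero, and $B_2\supset\mathfrak h$ is irreducible. Each contains an invertible antidiagonal matrix, so each pairs non-trivially with $\mathfrak n$. If $x$ had values in $B_1$, it would be unramified at $\Sigma$ because $\mathfrak n\cap B_1=0$. It would then lie in $H^1_f(\QQ,B_1)$, which vanishes by the finiteness of class numbers. So we can apply Lemma \ref{cheb} to the $B_2$-component of $x$ and a non-zero component of $x^*$. This proves the claim.

Add $\ell$ to $\Sigma$. Reciprocity against $x^*$ shows that every class in the new Selmer group is trivial at $\ell$. The new group is thus a subspace of $X$ that does not contain $x$. After finitely many steps $X=X^*=0$.

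Let $X^*_j$ be the limit in $n$ of the dual Selmer groups of $\ad^\circ(1)/p^j$. The local conditions come from saturated lattices, so $X_j^*$ maps onto the $p^j$-torsion of $\varinjlim_jX_j^*$ with bounded kernel. This direct limit is cofinitely generated of corank $\dim X^*=0$. Hence $\#X_j^*\le p^C$ for all $j$. Fix $j=C+1$.

\emph{Successive approximation.} Fix $n$ such that the dual Selmer group modulo $p^j$ has order at most $p^C$. Suppose that $\varrho$ is a representation modulo $p^m$, with $m$ large, which is unramified outside $S_n$, has determinant $\chi_{\rm cyc}$ and is close to $\rho$. Suppose that at each $v\in S_n$ it is the reduction of some $\varrho_v\in\cC_v$.

Lift $\varrho$ to a continuous map $\tilde\varrho:G_{\QQ,S_n}\to{\rm GL}(T)$ of determinant $\chi_{\rm cyc}$. Consider its failure to be multiplicative and its differences from the $\varrho_v$. Divided by $p^m$ and reduced modulo $p^j$, these form a $2$-cocycle in the Selmer complex of $\ad^\circ/p^j$. By Poitou--Tate duality, the $H^2$ of this complex has the same order as the dual Selmer group. So $p^C$ times the cocycle is a coboundary. This gives a cochain $b$ such that $(1+p^{m-C}b)\tilde\varrho$ is a homomorphism modulo $p^{m+1}$, which at $v$ has the form $(1+p^{m-C}x_v)\varrho_v$ with $x_v$ in the local condition. By $(*)$ it is again locally the reduction of elements of $\cC_v$.

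For almost all $n$ we can start with $\varrho=\rho$, and with a value of $m$ that tends to infinity with $n$. The iteration converges to a representation $\rho_n$ that satisfies (a) and lies in $\cC_v$ for all $v\in S_n$. It is odd, irreducible and de Rham with Hodge--Tate weights $0$ and $1$. The Fontaine--Mazur Conjecture is known for such representations when $p$ is odd (see \cite{Pan} and its references, and \cite{XZ} for the last cases with $p=3$). So $\rho_n$ comes from a newform $g_n$. The Weil bound forces $c_{\ell_n}\ne0$, and local-global compatibility gives the level and (c).
\end{proof}

We fix $\Sigma$ and $g_n$ satisfying both Lemma \ref{kill} and Proposition \ref{lift}. We may decrease the $m_n$, provided that they still tend to infinity. We often write $\ell$ for $\ell_n$.

\section{Congruences between zeta elements}

Let $T_n$ be the module $T$ with the action $\rho_n$ and the Weil pairing of $E$. Choose an equivariant map $\pi_n:H(M_n)\to T_n$ that is non-zero modulo $p$. Since $V$ is absolutely irreducible,
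\begin{equation}\label{order}
\ZZ_p[\rho(G_\QQ)]\supset p^C{\rm End}(T).
\end{equation}
The same then holds for $\rho_n$, so the image of $\pi_n$ contains $p^CT_n$.

\subsection{Modular parametrizations}

Let $\pi_E:H(N)\to T$ come from a modular parametrization. Write $\beta_a$ for the degeneracy map given by $q\mapsto q^a$, and put
\[ \pi_n^\circ=\pi_E\circ\prod_{\ell\in\Sigma}(\beta_1-\epsilon_\ell\beta_\ell):H(M_n)\to T. \]

Fix a prime $v\equiv1\pmod N$ outside $S$, and put $\theta=T_v-v-1$. For the levels $N\mid M\mid M\ell\mid M_n$, this operator kills
\begin{itemize}
\item the divisors supported on the cusps;
\item the cokernel of $(\beta_1,\beta_\ell):H(M\ell)\to H(M)^2$, which by Ihara's lemma is dual to the $p$-part of the Shimura subgroup \cite{Ri1,LO};
\item the component group of $J_0(M\ell)$ at $\ell$ \cite[Th.~3.12]{Ri2}.
\end{itemize}
It acts on $T$ by a fixed non-zero scalar.

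\begin{lemma}\label{mazur}
There are $b_n\in\ZZ_p$ of bounded valuation such that $p^C\pi_n\equiv b_n\pi_n^\circ\pmod{p^{m_n}}$.
\end{lemma}

\begin{proof}
Put $m=m_n$. Let $\alpha:H(M\ell)\to T/p^m$ be equivariant, with $\alpha w_\ell=-\epsilon_\ell\alpha$ for the Atkin--Lehner involution $w_\ell$. By the Eichler--Shimura relation, $\alpha$ commutes with the good Hecke operators.

Let $H^{\rm t}$ be the toric part of $H(M\ell)$ at $\ell$, and let $H^{\rm new}\supset H^{\rm t}$ be the kernel of $(\beta_1,\beta_\ell)$. The quotient of $H^{\rm t}$ by $(\tau-1)H(M\ell)$ is the $p$-part of the component group. As $T$ is unramified at $\ell$, the map $\alpha\theta$ kills $H^{\rm t}$.

On $H^{\rm new}/H^{\rm t}$ Frobenius acts as $-w_\ell$ \cite[\S3]{Ri2}. It therefore acts by a scalar on the $G_\QQ$-submodule $\alpha\theta(H^{\rm new})$ of $T/p^m$. But it acts on $T/p^m$ as $\rho(c)$. By \eqref{order}, the submodule is killed by $p^C$.

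Thus a bounded multiple of $\alpha$ factors through the image of $(\beta_1,\beta_\ell)$. Composing with $\theta$ gives a map on all of $H(M)^2$. Since $w_\ell$ interchanges $\beta_1$ and $\beta_\ell$, we obtain
\[ p^C\alpha=\alpha'\circ(\beta_1-\epsilon_\ell\beta_\ell). \]
The map $\alpha':H(M)\to T/p^m$ is equivariant, and it inherits the signs of $\alpha$ under the other Atkin--Lehner involutions.

Apply this to $\pi_n$ at each prime of $\Sigma$ in turn. We reach an equivariant map $H(N)\to T/p^m$. A fixed Hecke operator kills $\ker\pi_E$ and acts on $T$ by a non-zero scalar. With \eqref{order}, this shows that a bounded multiple of the map is a scalar multiple of $\pi_E$. Finally, $b_n$ has bounded valuation because $\pi_n$ is non-zero modulo $p$.
\end{proof}

\begin{lemma}\label{local point}
There are classes $Y_n\in H^1_f(\QQ_p,T_n)$ that converge to a class $Y\in H^1_f(\QQ_p,T)$ with $\log_\omega(Y)\ne0$.
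\end{lemma}

\begin{proof}
Near the cusp $\infty$, the composite of the parametrization of $E$ with $\log_\omega$ is a non-zero convergent power series $\lambda(q)$ with $\lambda(0)=0$. Choose a small $q_0\in p\ZZ_p$ with $\lambda(q_0)\ne0$. Let $U_n$ be the Kummer class of the divisor $[q_0]-[\infty]$ on $X_0(M_n)$, and put $Y_n=p^C\pi_n(U_n)$. By Lemma \ref{mazur} these classes have the same limit as the classes $b_n\pi_n^\circ(U_n)$. Moreover
\[ \log_\omega\pi_n^\circ(U_n)=\sum_{a\mid M_n/N}\pm\lambda(q_0^a)\longrightarrow\lambda(q_0).\qedhere \]
\end{proof}

\subsection{The congruence}

Let $\gamma^\chi\in T$ be the class of $E^\chi(\RR)$, oriented so that the N\'eron differential $\omega_\chi$ of $E^\chi$ has positive integral. Choose $\gamma_n^\chi\to\gamma^\chi$ on which $\rho_n(c)$ acts as $\chi(-1)$. If $D>0$, the two classes $\gamma^\chi$ coincide and we make the same choice for both.

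Fix $\chi$. Let $z$ and $z_n$ be the zeta elements of \S\ref{sec kato} for $(T^\chi,\gamma^\chi)$ and $(T_n^\chi,\gamma_n^\chi)$. In both, only the Euler factors at $S$ are removed.

\begin{proposition}\label{cong}
The classes $p^Cz$ and $p^Cz_n$ are integral, and
\[ p^Cz_n\equiv\prod_{\ell\in\Sigma}(1-\epsilon_\ell\chi(\ell)\sigma_\ell^{-1})\cdot p^Cz \]
in $H^1(\ZZ_{S_n},T^\chi\otimes\Lambda/p^{m_n})$.
\end{proposition}

\begin{proof}
For $\xi\in{\rm SL}_2(\ZZ)$, Kato constructs an integral class in the Iwasawa cohomology of $H^1(Y_1(M_n)_{\overline\QQ},\ZZ_p(1))$, truncated at $S_n$ \cite[\S8.1]{Kato}. It depends on two auxiliary integers greater than $1$, which we take congruent to $1$ modulo $6M_n$ and modulo the primes in $S$. Take its $\chi$-component, push it to $Y_0(M_n)$ and apply $\theta$. This gives
\[ Z_\xi\in H^1(\ZZ_{S_n},H(M_n)\otimes\chi\otimes\Lambda). \]
Let $\delta_\xi\in H(M_n)$ be the image under $\theta$ of the symbol $\{\xi(0),\xi(\infty)\}$.

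The formulas of \cite[Th.~5.6 and \S9]{Kato} compute the dual exponentials of $Z_\xi$ on the whole modular curve, in terms of $\delta_\xi$ and the Hecke operators outside $S_n$. They therefore apply after either of the projections $p^C\pi_n$ and $b_n\pi_n^\circ$. The Iwasawa cohomology of each quotient is torsion-free of rank one, and a class in it is determined by its dual exponentials. So, up to a common sign, the two images of $Z_\xi$ are
\[ u\,a_nP_nz_n\qquad\text{and}\qquad u\,a_n^\circ P_n^\circ z. \]
Here $u\in\Lambda\setminus p\Lambda$ is the factor coming from the auxiliary integers, and $P_n$ and $P_n^\circ$ are the products of the Euler factors at $\Sigma$. The scalars $a_n$ and $a_n^\circ$ are the Weil pairings of $p^C\pi_n(\delta_\xi)$ with $\gamma^\chi_n$, and of $b_n\pi_n^\circ(\delta_\xi)$ with $\gamma^\chi$.

The symbols generate the relative homology, so we can choose $\xi$ such that $a_n$ has bounded valuation. By Lemma \ref{mazur}, the two images are congruent and $a_n^\circ/a_n\to1$. Also
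\[ P_n=\prod_{\ell\in\Sigma}(1-\epsilon_\ell\chi(\ell)\ell^{-1}\sigma_\ell^{-1}),\qquad
P_n^\circ\equiv P_n\prod_{\ell\in\Sigma}(1-\epsilon_\ell\chi(\ell)\sigma_\ell^{-1}). \]
The cohomology groups are kernels of maps between free modules over $\Lambda$ or $\Lambda/p^{m_n}$, and $uP_n\notin p\Lambda$. Hence $a_nz_n$ and $a_n^\circ z$ are integral, and $uP_n$ can be cancelled from the congruence.
\end{proof}

\section{The descent argument}

In this section $\chi$ is fixed, and we write $\Sigma^\pm$ for $\Sigma^\pm_\chi$. At $\ell\in\Sigma$ the module $T_n^\chi$ has the form \eqref{steinberg}, with $\epsilon=\pm1$ for $\ell\in\Sigma^\pm$. We scale the basis so that the Weil pairing of $e_1$ and $e_2$ has the same value as for the basis $\zeta,(q^{1/p^m})_m$ of a Tate curve of period $q$. For a Tate curve this gives $c_\ell={\rm ord}_\ell(q)$. At split primes we use the same basis for both $\chi$.

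\begin{theorem}\label{limit}
The following limit exists in $\QQ_p$, and
\[ \lim_n\ \frac{L_S(g_n,\chi,1)}{\per(\gamma_n^\chi)}\cdot\frac{\log_{g_n}(Y_n)}{\log_{\omega_\chi}(Y)}\cdot\prod_{\ell\in\Sigma^+}c_\ell^{-1}\ \sim\ 2^{\#\Sigma^-}\zeta(E^\chi). \]
\end{theorem}

\subsection{A lemma on Pfaffians}

\begin{lemma}\label{pfaff}
Let $W$ be a $\QQ_p$-space of dimension $k+1$. Let $f_i,t_i$ $(0\le i\le k)$ be linear forms such that the quadratic form $\sum_if_it_i$ vanishes on $W$. Then any two non-zero products $\phi_0\wedge\dots\wedge\phi_k$ with $\phi_i\in\{f_i,t_i\}$ differ by a square factor.
\end{lemma}

\begin{proof}
After interchanging some $f_i$ with $t_i$, we may assume that one product is $t_0\wedge\dots\wedge t_k$. Write $f_i=\sum_ja_{ij}t_j$. The hypothesis says that $(a_{ij})$ is alternating. The ratio of the two products is a non-zero principal minor of this matrix, and so is the square of a Pfaffian.
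\end{proof}

\subsection{Choice of the presentation}

Put $\mathbb T=T_n^\chi\otimes\Lambda$, and let $\ell\in\Sigma$. The relation $\Fr\,\tau=\tau^\ell\,\Fr$ gives the usual complex $\mathbb T\to\mathbb T^2\to\mathbb T$ that computes $\rgamma(\QQ_\ell,\mathbb T)$. Its second differential is
\[ (x_{\Fr},x_\tau)\mapsto(1-\tau^\ell)x_{\Fr}+\Bigl(\Fr-\sum_{i=0}^{\ell-1}\tau^i\Bigr)x_\tau. \]
Write $x_{\Fr}=f'e_1+fe_2$ and $x_\tau=te_1+t'e_2$. The two coordinates of the differential are then $-\ell$ times
\begin{equation}\label{rows}
(1-\epsilon\sigma_\ell^{-1})t+c_\ell f+\tfrac{\ell-1}{2}c_\ell t'
\qquad\text{and}\qquad(1-\epsilon\ell^{-1}\sigma_\ell^{-1})t'.
\end{equation}
Recall that $\ell\equiv-1$ and $c_\ell\equiv0$ modulo $p^{m_n}$.

If $\ell\in\Sigma^+$, the second expression is a unit times $t'$. Eliminating $t'$ leaves the single row $(1-\sigma_\ell^{-1})t_\ell+c_\ell f_\ell$, where $t_\ell=t$ and $f_\ell=f$. The forms $t_\ell$ and $f_\ell$ are coordinates on $H^1(\QQ_\ell,T^\chi/p^{m_n})$, and \eqref{sign1} gives
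\begin{equation}\label{at l}
\langle x,y\rangle_\ell=f_\ell(x)t_\ell(y)+t_\ell(x)f_\ell(y).
\end{equation}
If $\ell\in\Sigma^-$, the coefficient of $t$ in the first expression is a unit. What remains is the row $(1+\ell^{-1}\sigma_\ell^{-1})t_\ell$, where now $t_\ell=t'$. In both cases, modulo $p^{m_n}$, the singular quotient $\rgamma_{/f}(\QQ_\ell,-)$ is the complex of rank one in degrees $1$ and $2$ with differential $1-\sigma_\ell^{-1}$, and $t_\ell$ is its coordinate in degree $1$.

Take a minimal presentation of $\rgamma(\ZZ_{S_n},\mathbb T)[1]$. Its size is bounded in $n$. Represent the localization maps by maps of complexes, and use them to regard $t_\ell$ and $f_\ell$ as linear forms on $\Lambda^{h+1}$. By Poitou--Tate duality, the global $H^2$ maps onto the sum of the local $H^2$ at $\Sigma$. So we can choose a basis of $\Lambda^h$ for which the local rows above are among the rows of the presentation.

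Number the primes of $\Sigma^+$ from $1$ to $k$. Let $A_n$ be the matrix formed by the $t_\ell$ for $\ell\in\Sigma^-$ and by the rows that do not belong to primes of $\Sigma$. Apply Theorem \ref{kato} to $P_nz_n$, with $P_n$ as in the proof of Proposition \ref{cong}. The factors of $P_n$ at $\Sigma^+$ are units, and those at $\Sigma^-$ cancel against the same factors in the rows. We obtain
\begin{equation}\label{zn}
z_n=\cL_n\cdot\Delta\bigl(((1-\sigma_i^{-1})t_i+c_if_i)_{1\le i\le k},\,A_n\bigr),\qquad\varpi\cL_n\in\Lambda[1/p].
\end{equation}

Modulo $p^{m_n}$, the cohomology complex of $\ZZ_S$ is the mapping fibre of the map from that of $\ZZ_{S_n}$ to the singular quotients at $\Sigma$. Cancelling the top terms of these quotients shows that
\[ d^{(n)}=(t_1,\dots,t_k,A_n) \]
is a presentation of $\rgamma(\ZZ_S,T^\chi\otimes\Lambda/p^{m_n})[1]$. At the trivial character, the $i$-th basis vector of its target represents $\partial x$, where $x$ is the singular class at the $i$-th prime with $t_i(x)=1$. (In the mapping fibre of the unshifted complexes it would represent $-\partial x$, and the shift reverses this sign.) By \eqref{sign2} and \eqref{at l},
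\begin{equation}\label{dual}
(-,y)\text{ takes the value }f_i(y)\text{ on the $i$-th basis vector}\qquad(1\le i\le k).
\end{equation}

\subsection{Passage to the limit}

Modulo $p^{m_n}$, the vector $\Delta$ in \eqref{zn} equals $\prod_i(1-\sigma_i^{-1})\Delta(d^{(n)})$. The coordinates of $\Delta(d^{(n)})$ generate the reduction of the Fitting ideal of $H^2(\ZZ_S,T^\chi\otimes\Lambda)$, which is a fixed non-zero ideal. So the power of $p$ that divides this vector is bounded. Since $p^Cz_n$ is integral, it follows that $p^C\varpi\cL_n\in\Lambda$.

Substitute \eqref{zn} in Proposition \ref{cong}, and cancel the elements $1-\sigma_i^{-1}$, which are not zero-divisors in $\Lambda/p^{m_n}$. This gives
\[ p^C\varpi\cL_n\,\Delta(d^{(n)})\equiv\prod_{\ell\in\Sigma^-}(1+\sigma_\ell^{-1})\cdot p^C\varpi z\pmod{p^{m_n}}. \]

Choose homotopy equivalences modulo $p^{m_n}$ between $d^{(n)}$ and a fixed presentation for $T^\chi\otimes\Lambda$. All our data are now matrices of bounded size over the compact ring $\Lambda$ or its quotients, so they have limits. We denote the limits by $t_i$, $f_i$, $A$ and $\cL_\infty$. Then $d=(t_1,\dots,t_k,A)$ is a presentation of $\rgamma(\ZZ_S,T^\chi\otimes\Lambda)[1]$, it satisfies \eqref{dual}, and
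\begin{equation}\label{zlimit}
2^{\#\Sigma^-}z=\cL_\infty\,\Delta(d).
\end{equation}

\subsection{The proof of Theorem \ref{limit}}

From now on all rows are specialized at the trivial character. Put $W=\ker A\subset\QQ_p^{h+1}$. For each $m$ and almost all $n$, an integral vector of $W$ is a cocycle modulo $p^m$ in the presentation for $g_n$. So $W$ embeds in $\bH^1_\Sigma(V^\chi)$, and its elements are unramified at $\Sigma^-$.

Localization at $p$ gives the forms $f_0,t_0$ of \S\ref{signs}, for the curve $E^\chi$, on $W$. We extend them arbitrarily to $\QQ_p^{h+1}$. One has $H^1(\QQ_v,V^\chi)=0$ for $v\in S\setminus\{p\}$. Global reciprocity, with \eqref{at p} and \eqref{at l}, therefore gives
\[ \sum_{i=0}^kf_it_i=0\quad\text{on }W. \]
The common kernel of $t_0,f_1,\dots,f_k$ on $W$ lies in $\Sel_\Sigma(V^\chi)$, which is zero. As $A$ has $h-k$ rows, we conclude that $\dim W=k+1$ and that
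\[ \delta_1:=\det(t_0,f_1,\dots,f_k,A)\ne0. \]

By \eqref{zn},
\[ z_n(0)\prod_ic_i^{-1}=\cL_n(0)\,\Delta(f_1,\dots,f_k,A_n). \]
These classes converge to $\cL_\infty(0)\Delta(f_1,\dots,f_k,A)\in W$. Pair them at $p$ with $Y_n$, and use \eqref{recip} and Lemma \ref{local point}. This shows that the limit in the theorem exists and equals $\cL_\infty(0)\delta_1$.

We next compute $\zeta(E^\chi)$. The forms $f_1,\dots,f_k$ have no common kernel on $H^1_{\rm str}\subset W$, since $t_0$ vanishes there. After renumbering, we may assume that $f_1,\dots,f_a$ restrict to a basis of the dual of $H^1_{\rm str}$. Let $y_1,\dots,y_a$ be the dual basis.

By \eqref{dual}, the row of $d$ that corresponds to $(-,y_j)$ is $t_j$ plus a combination of $t_{a+1},\dots,t_k$ and the rows of $A$. So the change of basis required in \S\ref{leading} is unipotent and alters only the first $a$ rows. Let $\phi_0\in\{f_0,t_0\}$ be the form with $\phi_0(y_0)=1$. Then $\phi_0\wedge f_1\wedge\dots\wedge f_a$ takes the value $1$ on $y_0\wedge\dots\wedge y_a$. By \eqref{def eta}, \eqref{def zeta} and \eqref{zlimit},
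\[ 2^{\#\Sigma^-}\zeta(E^\chi)=\cL_\infty(0)\delta_2,\qquad
\delta_2:=\det(\phi_0,f_1,\dots,f_a,t_{a+1},\dots,t_k,A)\ne0. \]
Lemma \ref{pfaff} gives $\delta_1\sim\delta_2$, and the theorem follows.\qed

\section{The proof of Theorem \ref{key}}

Put
\[ Q_n=\frac{\sqrt D\,L(g_n,1)L(g_n,\chi_K,1)}{\per(\gamma_n^1)\per(\gamma_n^{\chi_K})}. \]
Multiply the formulas of Theorem \ref{limit} for the two characters $\chi$. Since $\omega_{\chi_K}=\omega/\sqrt D$, the logarithms contribute $\sqrt D$ times a square. By Proposition \ref{lift}(c), the Euler factors at $S$ converge to $\Eul_S(E)\Eul_S(E^K)$. A split prime of $\Sigma$ contributes either $c_\ell^{-2}$ on the left or $4$ on the right. An inert prime contributes $c_\ell^{-1}$ on the left and $2$ on the right. So there are $x_n\in\QQ_p$ such that
\begin{equation}\label{product}
\mathfrak s(E)\mathfrak s(E^K)\Tam(E)\Tam(E^K)\sim
\begin{cases}\lim_n x_n^2Q_n&\text{if }D>0,\\[2pt]
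\lim_n x_n^2Q_n/(2c_\ell)&\text{if }D<0,\end{cases}
\end{equation}
where $\ell$ is the inert prime.

\subsection{The real case}

Suppose that $D>0$. All primes dividing $2M_n$ split in $K$, and $\gamma_n^1=\gamma_n^{\chi_K}$. By the Manin--Drinfeld theorem $L(g_n,1)/\per(\gamma_n^1)\in\QQ_p$. Theorem \ref{wald} then shows that $Q_n$ is a square, possibly zero. By \eqref{product} and Lemma \ref{tam}, so is $\mathfrak s(E)\mathfrak s(E^K)$.

\subsection{The imaginary case}

Suppose that $D<0$. Then $\ell$ divides $M_n$ exactly and is its only non-split prime divisor. Use $\pi_n$ to identify $T_n[1/p]$ with the $g_n$-part of $H(M_n)[1/p]$. The Weil pairing of $J_0(M_n)$ restricts to $\lambda_n$ times the pairing of $T_n$, for some $\lambda_n\in\QQ_p^\times$. We compute $\lambda_n$ at infinity and at $\ell$.

The Weil pairing is related to the intersection pairing by the same formula for all Jacobians, including $E$. So the intersection number of $\gamma_n^1$ and $\gamma_n^{\chi_K}$ on $X_0(M_n)$ is $\lambda_n\iota_n$, where $\iota_n$ tends to the intersection number $\iota=\gamma^1\cdot\gamma^{\chi_K}$ on $E$. The periods of $\omega$ along these two cycles lie in $\RR_{>0}$ and $i\RR_{>0}$, so $\iota>0$. If $\Delta_E>0$, the period lattice is rectangular and both real loci have two components, so $\iota=4$. If $\Delta_E<0$, then $\iota=2$. Riemann's bilinear relation gives
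\begin{equation}\label{riemann}
8\pi^2(g_n,g_n)=\frac{2\per(\gamma_n^1)\per(\gamma_n^{\chi_K})}{i\lambda_n\iota_n},
\end{equation}
where $(g_n,g_n)$ is the integral of $|g_n|^2dx\,dy$ over $X_0(M_n)(\CC)$.

The character group of $J_0(M_n)$ at $\ell$ consists of the divisors of degree zero on the supersingular points. Let $[-,-]$ be its positive definite monodromy pairing, and let $\xi$ be the image of $e_2$ in its extension of scalars to $\QQ_p$. This is an eigenvector for $g_n$. The Picard--Lefschetz formula expresses $[\xi,\xi]$ through the Weil pairing of $(\tau-1)e_2$ with $e_2$. For a Tate curve it gives $[\xi,\xi]={\rm ord}_\ell(q)=c_\ell$. With our scaling of $e_1$ and $e_2$ it therefore gives
\begin{equation}\label{monodromy}
[\xi,\xi]=\lambda_nc_\ell.
\end{equation}

Finally we use Gross's formula \cite{Gr}, in the form proved for arbitrary level in \cite[Th.~1.2]{CST}. As $M_n$ is prime to $D$ and $\mathcal O_K^\times=\{\pm1\}$, it states that
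\[ \sqrt{|D|}\,L(g_n,1)L(g_n,\chi_K,1)=8\pi^2(g_n,g_n)\frac{[P_K,\xi]^2}{[\xi,\xi]}, \]
where $P_K$ is the sum of an orbit of Gross points under the class group of $K$. Together with \eqref{riemann} and \eqref{monodromy}, this yields
\[ \frac{Q_n}{2c_\ell}=\frac1{\iota_n}\Bigl(\frac{[P_K,\xi]}{\lambda_nc_\ell}\Bigr)^2. \]
So the left-hand side of \eqref{product} is $\iota$ times a square. By Lemma \ref{tam} one has $\Tam(E)\Tam(E^K)\sim\iota$. Hence $\mathfrak s(E)\mathfrak s(E^K)$ is a square, and Theorem \ref{key} is proved.\qed

\end{document}
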